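# Spectral edge and orbit counting on non-amenable covers of hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal M=\Gamma\backslash\mathbb H^{d+1}$, with $\Gamma\neq\{e\}$, be a regular cover of a closed hyperbolic manifold whose deck group is non-elementary and word hyperbolic. We show that the correlations of the geodesic flow on $\mathrm T^1(\mathcal M)$ are asymptotic to $t^{-3/2}e^{(\delta-d)t}$ times an average of products of Burger–Roblin measures. The orbital function of $\Gamma$ is asymptotic to a multiple of $e^{\delta T}T^{-3/2}$, and the number of closed geodesics of the base that lift to closed curves is asymptotic to a multiple of $e^{\delta T}T^{-5/2}$. The proof combines the analysis of complementary series due to Edwards and Oh with a local limit theorem for the heat kernel, which we prove for every cover of a closed Riemannian manifold with such a deck group.

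## 1. Introduction

Let $\mathcal M_0=\Gamma_0\backslash\mathbb H^{d+1}$ be a closed hyperbolic manifold, with $\Gamma_0<G=\mathrm{SO}^\circ(d+1,1)$, and let $\mathcal M=\Gamma\backslash\mathbb H^{d+1}$ be the cover given by a non-trivial normal subgroup $\Gamma$ of $\Gamma_0$. We assume that the deck group $Q=\Gamma_0/\Gamma$ is word hyperbolic and non-elementary. The Schottky covers of closed Riemann surfaces are examples. So is the cover defined by the normal closure of a sufficiently high power of any non-trivial element of $\Gamma_0$.

The critical exponent $\delta$ of $\Gamma$ satisfies $d/2<\delta<d$, by theorems of Jaerisch [Ja] and Brooks [Br]. The spectrum of the non-negative Laplacian $\Delta$ on $L^2(\mathcal M)$ begins at $\lambda_0=\delta(d-\delta)$ [Su], and $\lambda_0$ is neither an eigenvalue nor isolated. In place of a base eigenfunction, each point $\xi$ of the Gromov boundary $\partial Q$ determines a positive solution $\phi_\xi$ of $\Delta\phi=\lambda_0\phi$ (Proposition 3.6). Let $m_\xi^{\mathrm{BR}}$ and $m_\xi^{\mathrm{BR}_*}$ be the associated unstable and stable Burger–Roblin measures (§2.3).

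Write $\mathcal G^t$ for the geodesic flow and $dx$ for the Liouville measure, normalized to project to the Riemannian volume. Put
$$J(s)=\int_{\mathbb R^d}(1+|x|^2)^{-s}\,dx,\qquad c(s)=J(s)/J(d).$$
Our main result determines the asymptotics of the correlation function.

**Theorem 1.1.** *There is a finite measure $\mu$ of full support on $\partial Q$ such that, for all $\psi_1,\psi_2\in C_c(\mathrm T^1(\mathcal M))$,*
$$\lim_{t\to+\infty}t^{3/2}e^{(d-\delta)t}\int\psi_1(\mathcal G^tx)\psi_2(x)\,dx=(2\delta-d)^{3/2}c(\delta)\int_{\partial Q}m_\xi^{\mathrm{BR}}(\psi_1)\,m_\xi^{\mathrm{BR}_*}(\psi_2)\,d\mu(\xi).$$
*If $\delta>d-1$, which is automatic for $d\le2$, the same holds for the frame flow on $\Gamma\backslash G$.*

Set $\Phi(x,y)=\int_{\partial Q}\phi_\xi(x)\phi_\xi(y)\,d\mu(\xi)$. This is a positive, continuous, $Q$-invariant kernel on $\mathcal M$, and we also regard it as a kernel on $\mathbb H^{d+1}$.

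**Corollary 1.2.** *For all $x,y\in\mathbb H^{d+1}$, as $T\to\infty$,*
$$\#\{\gamma\in\Gamma:\operatorname{dist}(x,\gamma y)\le T\}\sim\frac{(2\delta-d)^{3/2}J(\delta)}{\delta}\,\Phi(x,y)\,\frac{e^{\delta T}}{T^{3/2}}.$$

**Theorem 1.3.** *The number of oriented primitive closed geodesics in $\mathcal M_0$ of length at most $T$ that lift to closed curves in $\mathcal M$ is asymptotic to*
$$\frac{(2\delta-d)^{3/2}}{\delta}\Big(\int_{\mathcal M_0}\Phi(x,x)\,dx\Big)\frac{e^{\delta T}}{T^{5/2}}.$$

**Remark 1.4.**

1. Roblin [Ro] solved the mixing and counting problems for all groups with finite Bowen–Margulis–Sullivan measure. That measure is infinite when $Q$ is infinite. For abelian $Q$, closed geodesics were counted by Phillips–Sarnak [PS] and Katsuda–Sunada [KS], and correlations and orbits were treated by Oh–Pan [OP]. For nilpotent $Q$, see [Ka]. These works decompose the cover over the unitary dual of $Q$, which is not practicable here.

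2. For non-amenable $Q$, earlier work concerns exponential growth rates ([Br], [DS], [Ja]) and conformal densities ([Sh], [BS]). We know of no earlier asymptotic formula, in any of the three problems above, for a non-amenable cover with $\Gamma\ne\{e\}$. Boulanger [Bo] compares the orbital function with the heat kernel under a hypothesis that forces $\delta=d$, and points out the difficulty of non-abelian covers. For $\delta>d/2$, the orbital function is related to the spectral measure of $\Delta$ in [BM].

3. We obtain no error terms. We do not treat the frame flow when $\delta\le d-1$, or closed geodesics with non-trivial image in $Q$.

The spectral input to these results needs no curvature assumption.

**Theorem 1.5.** *Let $\mathcal M$ be a connected regular cover of a closed Riemannian manifold $\mathcal M_0$, with non-elementary word hyperbolic deck group $Q$. Let $p_t$ be its heat kernel and $\lambda_0$ the bottom of its spectrum. There is a finite measure $\mu$ of full support on $\partial Q$ such that, for all $x,y\in\mathcal M$,*
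$$\lim_{t\to\infty}t^{3/2}e^{\lambda_0t}p_t(x,y)=\Phi(x,y):=\int_{\partial Q}\phi_\xi(x)\phi_\xi(y)\,d\mu(\xi).$$
*Moreover, for $f\in C_c(\mathcal M)$,*
$$\lim_{\epsilon\downarrow0}\epsilon^{-3/2}\big\|1_{[\lambda_0,\lambda_0+\epsilon]}(\Delta)f\big\|^2=\frac4{3\sqrt\pi}\int_{\partial Q}\Big|\int_{\mathcal M}f\phi_\xi\Big|^2d\mu(\xi).$$

For universal covers of negatively curved manifolds, this local limit theorem is due to Ledrappier and Lim [LL]. For symmetric random walks on hyperbolic groups it is due to Gouëzel [Go], after Gouëzel–Lalley [GL]. We follow the plan of [GL] and [Go]: prove Ancona's inequalities [An] up to $\lambda_0$, and then derive a differential equation for the derivative of the Green function. Both steps are carried out differently here. The first uses a Hardy inequality and Agmon's weights [Ag] instead of barriers. The second unfolds a trace over the space of triples, and needs neither symbolic dynamics nor mixing.

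The passage from $\Delta$ to the geodesic flow rests on the key observation of Edwards and Oh [EO]. The leading term of a matrix coefficient of a complementary series representation is carried by a single $\mathrm{SO}(d)$-type. It therefore vanishes on $\mathrm{SO}(d)$-invariant vectors unless the representation is spherical. In [EO] this is used to isolate one eigenvalue. We use it across a continuous spectrum, where no gap for the non-spherical part is available; the gap of [KKS] concerns geometrically finite groups. The correlation function then becomes a Laplace transform of a spectral measure of $\Delta$, up to an exponentially small error.

**Organization.** Section 2 collects background. Section 3 studies the Green function up to $\lambda_0$, and Section 4 proves Theorem 1.5. Section 5 contains the representation theory. Theorem 1.1, Corollary 1.2 and Theorem 1.3 are proved in Section 6.

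## 2. Preliminaries

Except in §2.3, Sections 2–4 take place in the setting of Theorem 1.5. By [Br], $\lambda_0>0$. Implied constants never depend on $\lambda\in[0,\lambda_0]$.

### 2.1. Coarse geometry of the cover

Fix $o\in\mathcal M$ and a bounded Borel fundamental domain $D$ for $Q$. Write $|xy|$ for distance, $(x|z)_p$ for the Gromov product, and $|q|$ for word length. The space $\mathcal M$ is Gromov hyperbolic, with compactification $\overline{\mathcal M}=\mathcal M\cup\partial Q$. Besides elementary hyperbolic geometry, we use three facts.

- **(H1)** [Go, §2] There is $l$ such that for all $q_1,q_2\in Q$, some $q_0$ with $|q_0|\le l$ satisfies $|q_1q_0q_2|\ge|q_1|+|q_2|$.
- **(H2)** (Rapid decay [dlH]) There is $\alpha$ such that if $f$ is supported on $\{|q|\le n\}$, then convolution by $f$ on $\ell^2(Q)$ has norm $\ll(1+n)^\alpha\|f\|_2$.
- **(H3)** [BHK, Lemma 4.10] There is $\kappa>0$ with the following property. For $p\in\mathcal M$, let $d_p$ be the length metric obtained by multiplying the line element at $y$ by $e^{-\kappa|py|}$. Then $d_p(x,z)\gg e^{-\kappa(x|z)_p}$ whenever $|xz|\ge1$.

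### 2.2. Green kernels

For $0\le\lambda\le\lambda_0$, define
$$R_\lambda(x,y)=\int_0^\infty e^{\lambda t}p_t(x,y)\,dt,\qquad S_\lambda(x,y)=\int_1^\infty e^{\lambda t}p_t(x,y)\,dt.$$
These kernels are symmetric, $Q$-invariant and increasing in $\lambda$. For $\lambda<\lambda_0$ they represent the operators $(\Delta-\lambda)^{-1}$ and $e^{\lambda-\Delta}(\Delta-\lambda)^{-1}$.

**Lemma 2.1.** *$R_{\lambda_0}$ is finite off the diagonal.*

*Proof.* Otherwise $R_{\lambda_0}\equiv\infty$, and there is exactly one positive solution $\phi$ of $\Delta\phi=\lambda_0\phi$ with $\phi(o)=1$ [Su, §2]. Hence $\phi\circ q=\chi(q)\phi$ for a positive character $\chi$ of $Q$.

Take a non-zero $f\ge0$ in $C_c^\infty(\mathcal M)$. Since $R_\lambda f(o)\to\infty$ as $\lambda\uparrow\lambda_0$, Harnack's inequality and elliptic estimates give $R_\lambda f/R_\lambda f(o)\to\phi$ locally uniformly. The identity $\langle R_\lambda f,f\circ q\rangle=\langle R_\lambda f,f\circ q^{-1}\rangle$ then yields $\chi(q)=\chi(q)^{-1}$. So $\phi$ descends to $\mathcal M_0$, which forces $\lambda_0=0$. This is a contradiction. ∎

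By Harnack's inequality and cocompactness, $R_\lambda(x,y)\gg e^{-C|xy|}$. The Gaussian upper bound for $t\le1$ gives $R_\lambda-S_\lambda\ll e^{-|xy|^2/C}$ for $|xy|\ge1$. On each set $\{|xy|\le r\}$, the kernel $S_\lambda$ is bounded above and below, by Lemma 2.1 and the parabolic Harnack inequality. Consequently
$$R_\lambda\asymp S_\lambda\ \text{ for }|xy|\ge1,\qquad R_\lambda/S_\lambda\to1\ \text{ uniformly as }|xy|\to\infty,\tag{2.1}$$
$$S_\lambda(x,x)\asymp1,\qquad S_\lambda(x',y)\ll e^{C|xx'|}S_\lambda(x,y).\tag{2.2}$$

Let $E=\overline B(p,r)$ with $r\ge1$. Let $R^E_\lambda$ be the Dirichlet Green kernel of $\mathcal M\setminus E$, extended by zero. Let $X$ be the diffusion generated by $-\Delta$, and $\mathsf t$ its hitting time of $E$. For $x\notin E$, define a measure on $\partial E$ by
$$h_x^E=\mathbb E_x[e^{\lambda\mathsf t};\ \mathsf t<\infty,\ X_{\mathsf t}\in\cdot\,].$$
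The strong Markov property gives, for $z\notin\partial E$,
$$R_\lambda(x,z)=R^E_\lambda(x,z)+\int R_\lambda(y,z)\,dh^E_x(y).\tag{2.3}$$
Taking $z=p$, we obtain
$$h_x^E(\partial E)\asymp_rR_\lambda(x,p).\tag{2.4}$$

**Lemma 2.2.** *For all $x,p,z\in\mathcal M$ and every solution $u\ge0$ of $\Delta u=\lambda u$ on $\mathcal M$,*
$$S_\lambda(x,z)\gg S_\lambda(x,p)S_\lambda(p,z),\qquad u(x)\gg S_\lambda(x,p)\,u(p).$$

*Proof.* By (2.2) and Harnack's inequality, we may move the points a bounded distance and assume that they are at least $2$ apart. Let $E=\overline B(p,1)$. Both $v=R_\lambda(\cdot,z)$ and $v=u$ satisfy $v(x)\ge\int v\,dh^E_x$, and $v\asymp v(p)$ on $E$. Now apply (2.4) and (2.1). ∎

### 2.3. The group $G$ and Burger–Roblin measures

Here $\mathcal M$ is as in Theorem 1.1. Let $K=\mathrm{SO}(d+1)$ be the stabilizer of a lift of $o$, also denoted $o$, and let $M=\mathrm{SO}(d)$. Then $\mathrm T^1(\mathcal M)=\Gamma\backslash G/M$, and $\mathcal G^t$ is right translation by a one-parameter group $a_t$ centralizing $M$. Fix $\omega\in K$ with $\omega a_t\omega^{-1}=a_{-t}$.

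Let $N$ and $\overline N$ be the stable and unstable horospherical subgroups. Define $H(g)\in\mathbb R$ by $g\in Ka_{H(g)}N$. We parametrize $\overline N$ by $\mathbb R^d$ so that
$$a_t\bar n_xa_{-t}=\bar n_{e^{-t}x},\qquad e^{H(\bar n_x)}=1+|x|^2.$$
Let $\rho$ be the right regular representation on $L^2(\Gamma\backslash G)$, with Haar measure projecting to the Riemannian volume.

Each $\phi_\xi$ is normalized by $\phi_\xi(o)=1$. By [Su, §2], there is a unique right $M$-invariant probability measure $\nu_\xi$ on $K$ with
$$\phi_\xi(go)=\int_Ke^{-\delta H(g^{-1}k)}\,d\nu_\xi(k).$$
By uniqueness, $\nu_\xi$ is $\Gamma$-conformal of dimension $\delta$ and depends continuously on $\xi$.

Normalize $dn$ so that $dr\,dn$ is the volume in the coordinates $a_rno$. In the coordinates $g=ka_rn$, the measure $e^{\delta r}d\nu_\xi(k)\,dr\,dn$ is $\Gamma$-invariant. It descends to the measure $m^{\mathrm{BR}_*}_\xi$ on $\Gamma\backslash G$, and we put $m_\xi^{\mathrm{BR}}(\psi)=m_\xi^{\mathrm{BR}_*}(\rho(\omega)\psi)$. Directly from the definition,
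$$m_\xi^{\mathrm{BR}_*}(\rho(ma_tn)\psi)=e^{(d-\delta)t}m_\xi^{\mathrm{BR}_*}(\psi),\qquad m_\xi^{\mathrm{BR}_*}(f)=\int_{\mathcal M}f\phi_\xi\quad(f\in C_c(\mathcal M)).\tag{2.5}$$

## 3. The Green function at the bottom of the spectrum

### 3.1. A Hardy inequality

Put $\Sigma_n(\lambda)=\sum_{|q|=n}S_\lambda(o,qo)^2$. The next lemma and its proof are adapted from [Go].

**Lemma 3.1.** *$\Sigma_n(\lambda)\ll1$ uniformly in $n$ and $\lambda$.*

*Proof.* Given $|q_1|=m$ and $|q_2|=n$, form $q=q_1q_0q_2$ as in (H1). By Lemma 2.2 and (2.2),
$$S_\lambda(o,qo)\gg S_\lambda(o,q_1o)S_\lambda(o,q_2o).$$
The element $q_1$ lies within bounded distance of the $m$-th vertex of a fixed geodesic from $e$ to $q$. So each $q$ arises from boundedly many pairs, and
$$\Sigma_m\Sigma_n\ll\sum_{i=0}^l\Sigma_{m+n+i}.$$
For $\lambda<\lambda_0$ we have $\sum_n\Sigma_n\asymp\|S_\lambda(o,\cdot)\|_2^2<\infty$. Thus $\Sigma^*=\max_n\Sigma_n$ is finite and $(\Sigma^*)^2\ll\Sigma^*$. The case $\lambda=\lambda_0$ follows by monotone convergence. ∎

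Write $S_\lambda=\sum_nS_\lambda^{(n)}$, where $S^{(n)}_\lambda$ is the restriction of the kernel to the sets $q_1D\times q_2D$ with $|q_1^{-1}q_2|=n$. By (2.2) and (H2), its operator norm on $L^2(\mathcal M)$ satisfies
$$\|S_\lambda^{(n)}\|\ll(1+n)^\alpha\,\Sigma_n(\lambda)^{1/2}.\tag{3.1}$$
Put $\mathcal E_\lambda(f)=\int(|\nabla f|^2-\lambda f^2)$ and $w_p(y)=(1+|py|)^{-\alpha-3}$.

**Lemma 3.2.** *There is $c_0>0$ such that $\mathcal E_\lambda(f)\ge c_0\int w_pf^2$ for all $\lambda<\lambda_0$, all $p\in\mathcal M$ and all real $f\in H^1(\mathcal M)$.*

*Proof.* Let $B=B(p,n)$ with $n\ge1$. Only the terms $S_\lambda^{(j)}$ with $j\ll n$ contribute to $1_BS_\lambda1_B$, and $\|R_\lambda-S_\lambda\|\le1$. So (3.1) and Lemma 3.1 give $\|1_BR_\lambda1_B\|\ll n^{\alpha+1}$. Hence
$$\|1_Bf\|^2\le\|1_BR_\lambda^{1/2}\|^2\,\mathcal E_\lambda(f)\ll n^{\alpha+1}\mathcal E_\lambda(f).$$
Multiply by $n^{-\alpha-3}$ and sum over $n$. ∎

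### 3.2. Ancona's inequalities

**Lemma 3.3.** *For every $A$ there is $n_0$ with the following property. If $n\ge n_0$, $E=\overline B(p,n)$, $(x|z)_p\le A$ and $2n\le|px|,|pz|\le100n$, then*
$$R_\lambda^E(x,z)\le e^{-20n}R_\lambda(x,z).$$

*Proof.* By monotone convergence we may assume $\lambda<\lambda_0$. Let $\vartheta=e^{\kappa n/2}d_p(x,\cdot)$, a bounded Lipschitz function. Outside $E$ we have
$$|\nabla\vartheta(y)|^2\le e^{-\kappa|py|}\le\tfrac12c_0w_p(y)$$
once $n$ is large.

Let $f=1_{B(x,1)}$ and $u=R^E_\lambda f\in H^1_0(\mathcal M\setminus E)$. Testing $(\Delta-\lambda)u=f$ against $e^{2\vartheta}u$ gives
$$\mathcal E_\lambda(e^\vartheta u)=\int|\nabla\vartheta|^2e^{2\vartheta}u^2+\int e^{2\vartheta}uf.$$
By Lemma 3.2 and Cauchy–Schwarz,
$$\|w_p^{1/2}e^\vartheta u\|\le2c_0^{-1}\|w_p^{-1/2}e^\vartheta f\|.$$
On $B(x,1)$ we have $\vartheta\le1$. On $B(z,1)$, (H3) gives $\vartheta\ge c_Ae^{\kappa n/2}-1$ with $c_A>0$. The balls $B(x,2)$, $B(z,2)$ and $E$ are pairwise disjoint, so Harnack's inequality in both variables yields
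$$R^E_\lambda(x,z)\ll\int_{B(z,1)}u\ll n^{\alpha+3}\exp(-c_Ae^{\kappa n/2}).$$
Since $R_\lambda(x,z)\gg e^{-200Cn}$, the lemma follows. ∎

**Proposition 3.4.** *There is $r_0$ such that if $r\ge r_0$, $x\ne z$, and $p$ lies on a geodesic from $x$ to $z$, then*
$$R_\lambda^{\overline B(p,r)}(x,z)\le4e^{-r/2}R_\lambda(x,z).$$

*Proof.* Let $E=\overline B(p,r)$; we may assume $x,z\notin E$. Parametrize the geodesic as $\mathsf c(t)$, with $\mathsf c(0)=p$. For $t_1,t_2>0$ with $-t_1,t_2$ in its domain, let $F(t_1,t_2)$ be the supremum of $R_\lambda^E(x',z')/R_\lambda(x',z')$ over
$$x'\in\overline B(\mathsf c(-t_1),t_1/10),\qquad z'\in\overline B(\mathsf c(t_2),t_2/10).$$
If $\min(t_1,t_2)\le r/2$, one of these points lies in $E$, and $F=0$.

Suppose $t_1\ge t_2>r/2$. Put $p'=\mathsf c(-t_1/2)$ and $B=\overline B(p',t_1/20)$. Both $(x'|\mathsf c(-t_1))_{p'}$ and $(z'|\mathsf c(t_2))_{p'}$ are at least $0.4t_1$, while $(\mathsf c(-t_1)|\mathsf c(t_2))_{p'}=0$. For large $r_0$, hyperbolicity therefore bounds $(x'|z')_{p'}$ by a constant depending only on $\mathcal M$. Lemma 3.3, with $n=t_1/20$, gives
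$$R^B_\lambda(x',z')\le e^{-t_1}R_\lambda(x',z').$$
A path that avoids $E$ either avoids $B$, or hits $B$ and avoids $E$ afterwards. Hence, by (2.3),
$$R^E_\lambda(x',z')\le R^B_\lambda(x',z')+\int R^E_\lambda(y,z')\,dh^B_{x'}(y)\le\big(e^{-t_1}+F(t_1/2,t_2)\big)R_\lambda(x',z').$$
So $F(t_1,t_2)\le e^{-t_1}+F(t_1/2,t_2)$. The symmetric inequality holds if $t_2\ge t_1>r/2$. Halving the larger parameter repeatedly, we get
$$F\le2\sum_{j\ge0}e^{-2^jr/2}\le4e^{-r/2}.\qquad∎$$

**Corollary 3.5.** *If $(x|z)_p\le A$, then $S_\lambda(x,z)\asymp_AS_\lambda(x,p)S_\lambda(p,z)$.*

*Proof.* The lower bound is Lemma 2.2. Fix $r\ge r_0$ with $4e^{-r/2}\le\frac12$. By (2.2), we may assume that $p$ lies on a geodesic from $x$ to $z$ and that $|px|,|pz|\ge r+2$. With $E=\overline B(p,r)$, Proposition 3.4, (2.3), Harnack's inequality and (2.4) give
$$R_\lambda(x,z)\le2\int R_\lambda(y,z)\,dh_x^E(y)\ll R_\lambda(p,z)R_\lambda(x,p).\qquad∎$$

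### 3.3. The Martin and Naïm kernels

Define
$$\mathsf K_\lambda(x,y)=\frac{S_\lambda(x,y)}{S_\lambda(o,y)},\qquad\Theta_\lambda(x,z)=\frac{S_\lambda(x,z)}{S_\lambda(x,o)S_\lambda(o,z)}.$$

**Proposition 3.6.** *Let $\xi\ne\zeta$ be points of $\partial Q$.*

1. *As $(\lambda,y)\to(\lambda_0,\xi)$, the functions $\mathsf K_\lambda(\cdot,y)$ converge locally uniformly to a positive solution $\phi_\xi$ of $\Delta\phi=\lambda_0\phi$.*
2. *As $(\lambda,x,z)\to(\lambda_0,\xi,\zeta)$, the numbers $\Theta_\lambda(x,z)$ converge to a limit $\Theta(\xi,\zeta)\in(0,\infty)$.*

Since these are joint limits, $\phi_\xi$ and $\Theta(\xi,\zeta)$ are continuous in the boundary points.

*Proof.* By (2.1), we may replace $S_\lambda$ by $R_\lambda$ in both limits.

(1) By Harnack's inequality and elliptic estimates, subsequential limits exist and are positive solutions equal to $1$ at $o$. Let $\phi,\phi'$ be two of them, and let $p$ tend to $\xi$ along a ray from $o$.

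Fix $x$. Once $p$ is far enough along the ray, $(x|y)_p$ is bounded by a constant depending only on $\mathcal M$ for all $y$ close enough to $\xi$. Corollary 3.5 then gives $\phi'(x)\ll S_{\lambda_0}(x,p)\phi'(p)$. Put $b=\inf\phi/\phi'$ and $u=\phi-b\phi'\ge0$. By Lemma 2.2,
$$\limsup_{p\to\xi}\frac{u(p)}{\phi'(p)}\ll\frac{u(x)}{\phi'(x)}.$$
The infimum of the right side over $x$ is zero, so $\phi(p)/\phi'(p)\to\inf\phi/\phi'$. In the same way, $\phi'(p)/\phi(p)\to\inf\phi'/\phi$. Thus the infimum and supremum of $\phi/\phi'$ agree, and $\phi=\phi'$.

(2) Let $\epsilon>0$. For $(x,z)$ near $(\xi,\zeta)$, geodesics from $x$ to $z$ pass within bounded distance of $o$. By Proposition 3.4, there is a ball $E$ centered at $o$ such that, for all such $x,z$,
$$W_\lambda(x,z):=R_\lambda(x,z)-R^E_\lambda(x,z)=(1+O(\epsilon))R_\lambda(x,z).$$
Let $z,z'$ be close to $\zeta$ and $\lambda$ close to $\lambda_0$. By (1), the functions $R_\lambda(\cdot,z)/R_\lambda(o,z)$ and $R_\lambda(\cdot,z')/R_\lambda(o,z')$ agree on $E$ up to a factor $1+O(\epsilon)$. By (2.3), so do $W_\lambda(x,z)/R_\lambda(o,z)$ and $W_\lambda(x,z')/R_\lambda(o,z')$.

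As $W_\lambda$ is symmetric, the same argument applies in the first variable. Hence
$$\Theta_\lambda(x,z)=(1+O(\epsilon))\,\Theta_\lambda(x',z')$$
for $x,x'$ near $\xi$, $z,z'$ near $\zeta$, and $\lambda$ near $\lambda_0$. For fixed $x',z'$, the quantity $\Theta_\lambda(x',z')$ converges as $\lambda\uparrow\lambda_0$. So the limit in (2) exists. It is finite and positive by Corollary 3.5. ∎

## 4. Leading term of the spectral measure

For $\lambda<\lambda_0$, set
$$Z(\lambda)=\int_{\mathcal M}S_\lambda(o,y)^2\,dy,\qquad d\mu_\lambda(y)=Z(\lambda)^{-1}S_\lambda(o,y)^2\,dy.$$

**Lemma 4.1.** *$Z(\lambda)\to\infty$ as $\lambda\uparrow\lambda_0$.*

*Proof.* Otherwise $\Sigma_n(\lambda_0)\to0$. Corollary 3.5 and the Morse lemma give $\Sigma_{m+n}\ll\Sigma_m\Sigma_n$, so $\Sigma_n(\lambda_0)$ decays exponentially. By (3.1), the operator norms $\|S_\lambda\|$ are then bounded. But $\|S_\lambda\|=e^{\lambda-\lambda_0}/(\lambda_0-\lambda)$. ∎

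**Lemma 4.2.** *As $\lambda\uparrow\lambda_0$, the measures $\mu_\lambda$ converge weakly on $\overline{\mathcal M}$ to a probability measure $\mu_*$ whose support is $\partial Q$.*

*Proof.* We have $q_*\mu_\lambda=\mathsf K_\lambda(qo,\cdot)^2\mu_\lambda$. By Lemma 4.1, (2.2) and Proposition 3.6, every weak limit $\mu'$ is carried by $\partial Q$ and satisfies
$$d(q_*\mu')(\xi)=\phi_\xi(qo)^2\,d\mu'(\xi)\qquad(q\in Q).\tag{4.1}$$
We show that the finite measures on $\partial Q$ satisfying (4.1) are proportional, by the shadow argument of Sullivan and Coornaert [Co].

A non-zero solution $\mu'$ has full support, because $Q$ acts minimally on $\partial Q$. Let $\mathcal O_q=\{\xi:(o|\xi)_{qo}\le A\}$. The complement of $q^{-1}\mathcal O_q$ has diameter tending to zero as $A\to\infty$, uniformly in $q$. So for large $A$ we have $\mu'(q^{-1}\mathcal O_q)\asymp1$. On $\mathcal O_q$, Corollary 3.5 gives $\phi_\xi(qo)\asymp S_{\lambda_0}(o,qo)^{-1}$. Now (4.1) yields
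$$\mu'(\mathcal O_q)\asymp S_{\lambda_0}(o,qo)^2,$$
with constants depending on $\mu'$ and $A$.

Consider the sets $\mathcal O_q$ for which $qo$ lies in an annulus of fixed large width and radius $n$ about $o$. They cover $\partial Q$ with bounded multiplicity, and their diameters tend to zero as $n\to\infty$. So any two non-zero solutions satisfy $\mu''(F)\ll\mu'(U)$ whenever $F$ is compact, $U$ is open and $F\subset U$. Therefore $\mu'\ge b\mu''$ for some $b>0$.

Take $b$ maximal. Then $\mu'-b\mu''$ satisfies (4.1) and dominates no positive multiple of $\mu''$. So it is zero. ∎

We will use the following standard consequence. If uniformly bounded functions $F_\lambda$ on $\mathcal M^j$ satisfy $F_\lambda(\mathbf y)\to F(\boldsymbol\xi)$ whenever $(\lambda,\mathbf y)\to(\lambda_0,\boldsymbol\xi)$ with $\boldsymbol\xi\in(\partial Q)^j$, then
$$\int F_\lambda\,d\mu_\lambda^{\otimes j}\to\int F\,d\mu_*^{\otimes j}.\tag{4.2}$$

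Let $\mathsf n$ be the integrated density of states, defined by $\int e^{-t\lambda'}d\mathsf n(\lambda')=\int_Dp_t(x,x)\,dx$. For $j=2,3$, put
$$Z_j(\lambda)=\int_D(S_\lambda^j)(x,x)\,dx=\int\frac{e^{j(\lambda-\lambda')}}{(\lambda'-\lambda)^j}\,d\mathsf n(\lambda'),$$
where $S_\lambda^j$ is the operator power.

**Proposition 4.3.** *There is $c_1>0$ such that $Z(\lambda)\sim c_1(\lambda_0-\lambda)^{-1/2}$ as $\lambda\uparrow\lambda_0$.*

*Proof.* By (4.2),
$$\frac{Z_2}{Z}=\int_D\int\mathsf K_\lambda(x,y)^2\,d\mu_\lambda(y)\,dx\longrightarrow c_2:=\int_D\int\phi_\xi(x)^2\,d\mu_*(\xi)\,dx>0.\tag{4.3}$$

To treat $Z_3$, let $\mathcal T\subset\overline{\mathcal M}^3$ be the open set of triples in which no two entries are the same point of $\partial Q$. A subset of $\mathcal T$ is relatively compact exactly when the three Gromov products at $o$ are bounded on it. Every triple in $\mathcal T$ has a center, defined up to bounded error, at which its three products are bounded. Hence $Q$ acts properly and cocompactly on $\mathcal T$, and there is $\chi\ge0$ in $C_c(\mathcal T)$ with $\sum_{q\in Q}\chi\circ q=1$.

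The function $S_\lambda(x,y)S_\lambda(y,z)S_\lambda(z,x)$ is $Q$-invariant. Its integral over $D\times\mathcal M^2$, which is $Z_3$, therefore equals its integral over $\mathcal M^3$ against $\chi$. This says that
$$\frac{Z_3}{Z^3}=\int_{\mathcal M^3}\Theta_\lambda(x,y)\Theta_\lambda(y,z)\Theta_\lambda(z,x)\,\chi(x,y,z)\,d\mu_\lambda^{\otimes3}.$$
The integrand is uniformly bounded by Corollary 3.5. It converges at triples of distinct boundary points by Proposition 3.6, and it vanishes near all other boundary triples. By (4.2), $Z_3/Z^3$ tends to a finite limit $c_3$. This limit is positive, since $\mu_*$ has full support and $\chi$ is positive at some triple of distinct boundary points.

Differentiating the spectral formula for $Z_2$, and using $0\le1-e^{-v}\le v$ for $v\ge0$, we get
$$Z_2'=2Z_3+O(Z_2).$$
As $Z_2\to\infty$, it follows that $(Z_2^{-2})'\to-4c_3c_2^{-3}$. Integrating from $\lambda$ to $\lambda_0$ gives $Z_2^{-2}\sim4c_3c_2^{-3}(\lambda_0-\lambda)$. The proposition follows from (4.3), with $c_1=\frac12\sqrt{c_2/c_3}$. ∎

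*Proof of Theorem 1.5.* Put $\mu=c_1\pi^{-1/2}\mu_*$. Let $f$ be a compactly supported complex measure on $\mathcal M$. Its spectral measure $\sigma_f$ is defined by
$$\int e^{-t\lambda'}d\sigma_f(\lambda')=\iint p_t\,df\,d\bar f.$$
Write $\Phi(f)=\int|\int\phi_\xi\,df|^2d\mu(\xi)$ and $\epsilon=\lambda_0-\lambda$. By (4.2) and Proposition 4.3,
$$\|S_\lambda f\|^2=Z(\lambda)\int\Big|\int\mathsf K_\lambda(x,y)\,df(x)\Big|^2d\mu_\lambda(y)=\big(\sqrt\pi\,\Phi(f)+o(1)\big)\epsilon^{-1/2}.$$
The function $F(t)=\int e^{-(t+2)(\lambda'-\lambda_0)}d\sigma_f(\lambda')$ is non-increasing, and
$$\int_0^\infty te^{-\epsilon t}F(t)\,dt=e^{2\epsilon}\|S_\lambda f\|^2.$$
Karamata's Tauberian theorem [Fe, XIII.5] gives $\int_0^TtF(t)\,dt=(2\Phi(f)+o(1))T^{1/2}$. By monotonicity, $F(t)=(\Phi(f)+o(1))t^{-3/2}$. Taking for $f$ the sum and the difference of the Dirac masses at $x$ and $y$ proves the first assertion. A second application of Karamata's theorem gives
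$$\sigma_f([\lambda_0,\lambda_0+\epsilon])=\Big(\frac4{3\sqrt\pi}\Phi(f)+o(1)\Big)\epsilon^{3/2},\tag{4.4}$$
which is the second assertion. ∎

The same Tauberian argument applied to $Z_2$ shows that
$$\mathsf n([\lambda_0,\lambda_0+\epsilon])\sim\frac4{3\sqrt\pi}\,\epsilon^{3/2}\int_D\Phi(x,x)\,dx.\tag{4.5}$$

## 5. Complementary series and their leading coefficients

For $\upsilon\in\hat M$ and $s\in\mathbb R$, let $I(\upsilon,s)$ be the space of smooth functions $u:G\to V_\upsilon$ with
$$u(gma_rn)=e^{-sr}\upsilon(m)^{-1}u(g).$$
The group acts by left translation, denoted $U^s$. The pairing $\langle u,w\rangle_K=\int_K(u(k),w(k))\,dk$ between $I(\upsilon,s)$ and $I(\upsilon,d-s)$ is $G$-invariant.

We recall the Langlands classification in this case ([Kn, Chapters VIII and XVI], [Hi]). Every non-tempered irreducible unitary representation of $G$ is the completion $\mathcal U(\upsilon,s)$ of some $I(\upsilon,s)$, with $d/2<s\le d$, for a non-zero positive semidefinite form $\langle u,\mathcal Av\rangle_K$. Here $\mathcal A:I(\upsilon,s)\to I(\upsilon,d-s)$ is a $G$-map. If $\upsilon$ is non-trivial, then $s\le d-1$. Each $K$-type $\tau$ occurs at most once in $I(\upsilon,s)$, so $\mathcal A$ acts on it by a scalar $a(\tau)\ge0$.

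The representation has a $K$-fixed vector exactly when $\upsilon$ is trivial. In that case let $\mathbf 1$ be the function equal to $1$ on $K$, normalize $\mathcal A\mathbf 1=\mathbf 1$, and set $\ell(v)=(\mathcal Av)(e)$. The Laplacian acts on the $K$-fixed line by $s(d-s)$. Let $\Xi_s(t)=\int_Ke^{-sH(a_{-t}k)}dk$ be the corresponding spherical function.

The next proposition is a form of the expansion and vanishing theorem of Edwards and Oh [EO]. We include a proof, because we need the endpoints of the complementary series and the product form of the leading term. A symmetry takes the place of their estimates for $a(\tau)$.

**Proposition 5.1.** *Fix $s_0\in(d/2,d)$ and $K$-types $\tau_1,\tau_2$, and put $\eta=\min\{1,s_0-d/2\}$. Let $u,v$ be vectors of types $\tau_1,\tau_2$ in an irreducible unitary representation $\pi$, and let $t\ge0$. With implied constants depending only on $s_0,\tau_1,\tau_2$, the following hold.*

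1. *If $\pi$ is tempered, or $\pi=\mathcal U(\upsilon,s)$ with $s\le s_0$, then $|\langle\pi(a_t)u,v\rangle|\ll e^{(s_0-d)t}\|u\|\|v\|$.*
2. *If $\pi=\mathcal U(\upsilon,s)$ with $s>s_0$, then*
$$\langle\pi(a_t)u,v\rangle=e^{(s-d)t}\big(L(u,v)+O(e^{-\eta t}\|u\|\|v\|)\big),$$
*where $L$ is a non-zero sesquilinear form on the $K$-finite vectors of $\pi$.*
3. *If $\upsilon$ is non-trivial and $v$ is $M$-invariant, then $L(u,v)=0$. If $\upsilon$ is trivial, then $L(u,v)=c(s)\,\ell(\pi(\omega)u)\,\overline{\ell(v)}$.*

*Proof.* The tempered case is [CHH]. Let $\pi=\mathcal U(\upsilon,s)$, and take $u\in I(\upsilon,s)$ and $w\in I(\upsilon,d-s)$. Writing the pairing as an integral over $\overline N$ and rescaling gives
$$\langle U^s(a_t)u,w\rangle_K=\frac{e^{(s-d)t}}{J(d)}\int_{\mathbb R^d}\big(u(\bar n_x),w(\bar n_{e^{-t}x})\big)\,dx.$$
With norms taken on $K$, we have
$$|u(\bar n_x)|\le\|u\|_\infty(1+|x|^2)^{-s},\qquad|w(\bar n_x)-w(e)|\ll\|w\|_{C^1}\min\{1,|x|\}\le\|w\|_{C^1}|x|^\eta.$$
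Put $\mathcal Ju=J(d)^{-1}\int u(\bar n_x)\,dx$. For $s_0\le s\le d$ we obtain
$$\langle U^s(a_t)u,w\rangle_K=e^{(s-d)t}\big((\mathcal Ju,w(e))+O(e^{-\eta t}\|u\|_\infty\|w\|_{C^1})\big).\tag{5.1}$$
For $d/2<s\le s_0$, we use instead the bound $\|u\|_\infty\|w\|_\infty\,\Xi_s(t)$, together with $\Xi_s(t)\le\Xi_{s_0}(t)\ll e^{(s_0-d)t}$.

Take $w=\mathcal Av$. Then $L(u,v)=(\mathcal Ju,(\mathcal Av)(e))$. The maps $u\mapsto\mathcal Ju$ and $v\mapsto(\mathcal Av)(e)$ are non-zero and $M$-equivariant. They are therefore onto $V_\upsilon$, and $L\ne0$.

On a fixed $K$-type all norms are equivalent, so
$$\|u\|_\infty\|\mathcal Av\|_{C^1}\ll\sqrt{a(\tau_2)/a(\tau_1)}\;\|u\|\|v\|.$$
The identity
$$\langle\pi(a_t)u,v\rangle=\overline{\langle\pi(a_t)\pi(\omega)v,\pi(\omega)u\rangle}\tag{5.2}$$
exchanges $\tau_1$ and $\tau_2$. We may thus assume $a(\tau_2)\le a(\tau_1)$, and (1) and (2) follow.

If $v$ is $M$-invariant, then $(\mathcal Av)(e)$ is fixed by $\upsilon(M)$, so it vanishes for non-trivial $\upsilon$. For trivial $\upsilon$ we have $\mathcal J\mathbf 1=c(s)$, and (5.2) gives
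$$\mathcal Ju=L(u,\mathbf 1)=\overline{L(\mathbf 1,\pi(\omega)u)}=c(s)\,\ell(\pi(\omega)u).$$
This proves (3). ∎

The following lemma reduces $M$-invariant vectors to $K$-invariant ones.

**Lemma 5.2.** *Let $\tau$ be a $K$-type containing a non-zero $M$-invariant vector. There are $r>0$ and a continuous, nowhere vanishing function $\beta_\tau$ on $[s_0,d]$ with the following property. Let $s\in[s_0,d]$, and let $l$ be a continuous functional on a representation $\pi$ of $G$ with $l\circ\pi(ma_tn)=e^{(d-s)t}\,l$. Then for every $M$-invariant $v$ of type $\tau$,*
$$l(v^\sharp)=\beta_\tau(s)\,l(v),\qquad\text{where }v^\sharp=\int_K\pi(ka_{-r})v\,dk.$$

*Proof.* The function $w(g)=l(\pi(g^{-1})v)$ belongs to $I(1,d-s)$. It is $M$-invariant and of type $\tau$. So on $K$ it equals $l(v)e_\tau$, where $e_\tau$ is the zonal spherical harmonic with $e_\tau(e)=1$. Hence
$$l(v^\sharp)=\langle U^{d-s}(a_{-r})w,\mathbf 1\rangle_K=l(v)\,\langle e_\tau,U^s(a_r)\mathbf 1\rangle_K.$$
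Call the last factor $\beta_\tau(s)$. By (5.1) it equals $e^{(s-d)r}(c(s)+O(e^{-\eta r}))$. Since $c(s)\ge1$, it does not vanish when $r$ is large. ∎

## 6. Proof of Theorem 1.1

Let $\mu$ be the measure of Theorem 1.5. We parametrize $[\lambda_0,d^2/4]$ by $\lambda'=s(d-s)$ with $s\in[d/2,\delta]$. Then $\lambda'-\lambda_0\sim(2\delta-d)(\delta-s)$ as $s\uparrow\delta$.

Let $\sigma_{f_1,f_2}$ be the spectral measure of $\Delta$ for $f_1,f_2\in C_c(\mathcal M)$. Let $F$ be a bounded measurable function on $[d/2,\delta]$ that is continuous at $\delta$. Integration by parts in (4.4), followed by polarization, gives
$$\lim_{t\to\infty}t^{3/2}\int F(s)e^{(s-\delta)t}\,d\sigma_{f_1,f_2}=(2\delta-d)^{3/2}F(\delta)\int_{\partial Q}\Big(\int f_1\phi_\xi\Big)\overline{\Big(\int f_2\phi_\xi\Big)}\,d\mu(\xi).\tag{6.1}$$

Decompose $\rho=\int^\oplus\pi_\zeta\,d\zeta$ into irreducible representations. The next lemma is a standard consequence of Herz's majorization.

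**Lemma 6.1.** *For almost every $\zeta$, if $\pi_\zeta=\mathcal U(\upsilon,s)$, then $s\le\delta$.*

*Proof.* Let $\psi_i\in L^2(\Gamma\backslash G)$ have type $\tau_i$. The functions $\psi_i^*(x)=\max_{k\in K}|\psi_i(xk)|$ are $K$-invariant and satisfy $\|\psi^*_i\|\ll_{\tau_i}\|\psi_i\|$. The compression of $\rho(a_t)$ to $L^2(\mathcal M)$ is a function of $\Delta$ of norm $\Xi_\delta(t)$. Hence
$$|\langle\rho(a_t)\psi_1,\psi_2\rangle|\le\langle\rho(a_t)\psi_1^*,\psi_2^*\rangle\ll_{\tau_1,\tau_2}e^{(\delta-d)t}\|\psi_1\|\|\psi_2\|.$$
The norm of a decomposable operator is the essential supremum of the norms of its components. So almost every $\pi_\zeta$ satisfies this bound for all $\tau_1,\tau_2$ and all rational $t\ge0$. Since $L\ne0$ in Proposition 5.1, we get $s\le\delta$. ∎

*Proof of Theorem 1.1.* Fix $s_0\in(d/2,\delta)$. First let $\psi_1,\psi_2\in C_c(\Gamma\backslash G)$ be $M$-invariant, of $K$-types $\tau_1,\tau_2$. Put
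$$f_1=(\rho(\omega)\psi_1)^\sharp,\qquad f_2=\psi_2^\sharp.$$
Both functions belong to $C_c(\mathcal M)$.

Apply Proposition 5.1 in each $\pi_\zeta$, and sum the errors using Lemma 6.1 and Cauchy–Schwarz. The components covered by part (1), together with all the error terms in part (2), contribute $O(e^{(\delta-d-\eta')t})$, where $\eta'=\min\{\eta,\delta-s_0\}$. By part (3), the non-spherical components have no leading term.

In a spherical component with $s>s_0$, Lemma 5.2 applied to $\ell$ shows that the leading coefficient is
$$\frac{c(s)}{\beta_{\tau_1}(s)\overline{\beta_{\tau_2}(s)}}\,\ell(f_{1,\zeta})\overline{\ell(f_{2,\zeta})}.$$
The vectors $f_{i,\zeta}$ are multiples of $\mathbf 1$, so $\ell(f_{1,\zeta})\overline{\ell(f_{2,\zeta})}=\langle f_{1,\zeta},f_{2,\zeta}\rangle$. Therefore
$$e^{(d-\delta)t}\langle\rho(a_t)\psi_1,\psi_2\rangle=\int_{s_0<s\le\delta}\frac{c(s)\,e^{(s-\delta)t}}{\beta_{\tau_1}(s)\overline{\beta_{\tau_2}(s)}}\,d\sigma_{f_1,f_2}+O(e^{-\eta't}).$$

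By (2.5), Lemma 5.2 also applies to the functional $m_\xi^{\mathrm{BR}_*}$ on $C_c(\Gamma\backslash G)$, with $s=\delta$. It gives
$$\int f_1\phi_\xi=\beta_{\tau_1}(\delta)\,m_\xi^{\mathrm{BR}}(\psi_1),\qquad\int f_2\phi_\xi=\beta_{\tau_2}(\delta)\,m_\xi^{\mathrm{BR}_*}(\psi_2).$$
Now (6.1) proves the theorem for $\psi_1$ and $\overline{\psi_2}$. By linearity, it holds for all $K$-finite $M$-invariant functions in $C_c(\Gamma\backslash G)$.

A general $M$-invariant $\psi\in C_c(\Gamma\backslash G)$ is a uniform limit of such functions supported in $(\operatorname{supp}\psi)K$, obtained by convolving with $K$-finite class functions on $K$. Each approximation error is bounded by a small multiple of a fixed $K$-invariant function in $C_c(\Gamma\backslash G)$, and for such functions the theorem is already known. This proves the first assertion.

If $\delta>d-1$, take $s_0>d-1$. Then every component with $s>s_0$ is spherical. The functionals $\ell$ and the Burger–Roblin measures are $M$-invariant, so replacing $\psi_i$ by its $M$-average changes neither the leading coefficients nor the main term. The same argument now applies to arbitrary $\psi_i\in C_c(\Gamma\backslash G)$. ∎

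*Proof of Corollary 1.2.* Write $\mathcal N(x,y;T)$ for the number of $\gamma$ being counted. Let $\mathsf a(t)\sim J(d)e^{dt}$ be the area of a sphere of radius $t$ in $\mathbb H^{d+1}$. For non-zero $f_1,f_2\ge0$ in $C_c(\mathcal M)$, polar coordinates and Theorem 1.1 give
$$\begin{aligned}\iint f_1(y)f_2(x)\,\mathcal N(x,y;T)\,dx\,dy&=\int_0^T\langle\rho(a_t)f_1,f_2\rangle\,\mathsf a(t)\,dt\\&\sim\frac{(2\delta-d)^{3/2}J(\delta)}{\delta}\,\frac{e^{\delta T}}{T^{3/2}}\iint f_1(y)f_2(x)\Phi(x,y)\,dx\,dy.\end{aligned}$$
Choose $f_1,f_2$ of integral one, supported within $\epsilon$ of $y$ and $x$. Then $\mathcal N(x,y;T)$ lies between the values of the left side at $T-2\epsilon$ and $T+2\epsilon$. Let $T\to\infty$, and then $\epsilon\to0$. ∎

*Proof of Theorem 1.3.* Let $g\in C_c^\infty(\mathbb R)$ be even, and define $h(s(d-s))=\int g(u)e^{(s-d/2)u}du$. The kernel of $h(\Delta)$ on $\mathcal M$ is the sum over $\Gamma$ of a compactly supported point-pair invariant. Integrate its diagonal over $D$. Since $\Gamma$ is a union of $\Gamma_0$-conjugacy classes, the unfolding in Selberg's trace formula [Ga] gives
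$$\int h\,d\mathsf n=\operatorname{vol}(\mathcal M_0)\int h\,d\mathsf n_0+\sum_{[\gamma]\subset\Gamma\setminus\{e\}}\frac{l_0(\gamma)\,g(l(\gamma))}{e^{d\,l(\gamma)/2}\det(1-e^{-l(\gamma)}m_\gamma)}.$$
Here $\mathsf n_0$ is the Plancherel measure of $\mathbb H^{d+1}$, supported on $[d^2/4,\infty)$. The sum runs over $\Gamma_0$-conjugacy classes, with length $l(\gamma)$, holonomy $m_\gamma\in\mathrm{SO}(d)$, and primitive length $l_0(\gamma)$ in $\Gamma_0$.

Take $g(u)=f(u-T)+f(-u-T)$, with $f\ge0$ a non-zero function in $C_c^\infty(\mathbb R)$. On $[d^2/4,\infty)$, the function $h$ decays rapidly, uniformly in $T$. Both $\mathsf n$ and $\mathsf n_0$ have polynomial growth, so this range contributes $O(1)$. For $s\in[d/2,\delta]$,
$$h=e^{(s-d/2)T}\int f(u)e^{(s-d/2)u}du+O(1).$$
There are $O(Te^{dT/2})$ non-primitive classes of length at most $T+O(1)$, and they contribute $O(T^2)$. The determinants are $1+O(e^{-T})$.

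Put $C_0=(2\delta-d)^{3/2}\int_D\Phi(x,x)\,dx$. Using (4.5) as in (6.1), and the inequality $\delta>d/2$, we obtain
$$\sum_{[\gamma]\subset\Gamma\ \text{primitive in }\Gamma_0}l(\gamma)\,e^{-d\,l(\gamma)/2}f(l(\gamma)-T)\sim C_0\,\frac{e^{(\delta-d/2)T}}{T^{3/2}}\int f(u)e^{(\delta-d/2)u}du.$$
Approximate $e^{du/2}1_{(-1,0]}(u)$ from above and below by such $f$. It follows that the number of these classes with length in $(T-1,T]$ is asymptotic to $C_0T^{-5/2}\int_{T-1}^Te^{\delta u}du$. Summing over consecutive unit intervals completes the proof. ∎
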